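\documentclass{amsart}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\newcommand{\bded}{{\mathfrak{BA}}}
\newcommand{\mthr}{{\mathfrak M}}
\newcommand{\hm}{\widehat{\mathfrak M}}
\newcommand{\G}{{\mathfrak G}}
\newcommand{\E}{{\mathbf E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand\supp{\operatorname{\mathsf{supp}}}
\newcommand\sym[1]{{\mathsf{Sym}(#1)}}
\def\pair<#1>{{\langle\!\langle}#1{\rangle\!\rangle}}

\begin{document}

\title{On growth and the Liouville property of automata groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
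We construct a finitely generated group of exponential growth on which every
probability measure with a finite first moment has trivial Poisson boundary.
This answers a question of Bartholdi and Erschler. The group is periodic and
is generated by a bounded automaton with six states. The proof goes through
the Mother groups and shows that, on any group generated by a finite bounded
automaton, all centered measures with a finite first moment have zero
asymptotic entropy.
\end{abstract}


\maketitle

\section*{Introduction}

A probability measure on a countable group is called \emph{Liouville} if the
Poisson boundary of the associated random walk is trivial. One of the oldest
sufficient conditions for this property is slow growth. Avez \cite{Avez74}
proved that all finitely supported measures on a group of subexponential growth
are Liouville. By the entropy criterion
\cite{Derriennic80,Kaimanovich-Vershik83} and Guivarc'h's inequality
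\cite{Guivarch80}, the same is true for all measures with a finite first
moment. The moment condition cannot be dropped
\cite{Erschler04,Erschler-Zheng20}.

Kaimanovich and Vershik \cite{Kaimanovich-Vershik83} raised the converse
problem: is exponential growth always witnessed by the boundary of some random
walk? The answer depends on which measures are allowed. Frisch, Hartman, Tamuz
and Vahidi Ferdowsi \cite{FHTV19} found a non-Liouville measure of finite
entropy on every finitely generated group which is not virtually nilpotent.
Such measures therefore exist on all groups of exponential growth, but also on
all groups of intermediate growth. At the other end, Bartholdi and Erschler
\cite{Bartholdi-Erschler17} constructed groups of exponential growth on which
all \emph{finitely supported} measures are Liouville.

This left open the class of measures with a finite first moment. In
\cite{Bartholdi-Erschler17} non-Liouville measures of this class serve as a
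tool for proving exponential growth, and it is asked there whether a group of
exponential growth can have none of them. If it could not, random walks would
characterize subexponential growth. We show that it can.

\medskip

\textbf{Main Result.} \emph{There is a finitely generated group of exponential
growth on which every probability measure with a finite first moment is
Liouville.}

\medskip

As in \cite{Bartholdi-Erschler17}, the measures are not assumed to be symmetric
or to generate the group. This is where the difficulty lies. For instance,
symmetric measures with a finite first moment on the lamplighter group
$\Z/2\wr\Z$ are Liouville, but measures with a drift need not be, and replacing
$\Z$ with the infinite dihedral group merely moves the latter into a subgroup of
index two.

Our group is generated by a \emph{bounded automaton} in the sense of Sidki
\cite{Sidki00}. Bartholdi, Kaimanovich and Nekrashevych \cite{BKN10}, following
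\cite{Bartholdi-Virag05,Kaimanovich05}, proved that all such groups are
amenable. They reduced the problem to an explicit family of \emph{Mother
groups} and found a Liouville measure on each of these. Amir, Angel, Matte Bon
and Vir\'ag \cite{AAMV16} then proved the Liouville property for all symmetric
finitely supported measures on groups generated by bounded automata. Matte Bon,
Nekrashevych and Zheng \cite{MNZ23} obtained it for symmetric measures with a
finite second moment on contracting groups of conformal dimension less than two.

For bounded automata we prove it for all \emph{centered} measures with a finite
\emph{first} moment (Theorem~\ref{thm:bounded}). Neither hypothesis can be
omitted. Every measure on a periodic group is centered, so it remains to find a
bounded automaton which generates a periodic group of exponential growth. There
is one with six states over eight letters.

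\medskip

The method comes from \cite{BKN10}. An element of a Mother group is written as
a generalized permutation matrix, and the entropy of a random matrix is bounded
by the sum of the entropies of its rows. In \cite{BKN10} the measure is chosen
so that the rows on the first level perform a slower random walk of the same
kind. We cannot choose the measure, so we go down to a deep level instead. We
estimate the rows there by counting passages between two small sets of
vertices, an idea taken from \cite{AAV13,AAMV16,MNZ23}. These passages are rare
if the induced walk on the boundary of the tree is recurrent, and we prove
recurrence without any symmetry: the Green function of a transient walk yields
a homomorphism to $\R$ with non-zero mean (Proposition~\ref{pr:rec}).
Exponential growth is obtained from words with a linear \emph{inverted orbit},
a mechanism due to Bartholdi and Erschler \cite{Bartholdi-Erschler12}.

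\medskip

Section~\ref{sec:main} contains the definitions, the precise statements and
some examples. Periodicity and exponential growth of our group are proved in
Section~\ref{sec:group}. In Section~\ref{sec:mother} we pass to the Mother
groups, and in Section~\ref{sec:liouville} we study random walks on them. Two
standard entropy inequalities are collected in the Appendix.

\section{Statement of the main result}\label{sec:main}

\subsection{Bounded automorphisms}

Let $X$ be a finite alphabet and $X^*$ the rooted tree of words over $X$.
Automorphisms of this tree act on the right, both on $X^*$ and on the set
$X^\omega$ of infinite words. The identity is denoted by $e$. The
\emph{section} $g_v$ of an automorphism $g$ at a vertex $v$ is defined by
$(vw)\cdot g=(v\cdot g)(w\cdot g_v)$, so that
\begin{equation}\label{eq:chain}
(gh)_v=g_v\,h_{v\cdot g}\;.
\end{equation}
We write $g=\pair<g_x>_{x\in X}\,\sigma$, where $\sigma\in\sym X$ is the action
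of $g$ on the first level, and we omit $\sigma$ if it is trivial. The group
$\sym X$ is identified with the group of \emph{rooted} automorphisms, those
with $g_x=e$ for all $x\in X$.

An automorphism $g$ is \emph{automatic} if it has finitely many distinct
sections. It is \emph{bounded} if the number of $v\in X^k$ with $g_v\ne e$ is
bounded independently of $k$. Bounded automatic automorphisms form a group
$\bded(X)$, and any group generated by a finite bounded automaton is a finitely
generated subgroup of $\bded(X)$; see \cite{Sidki00,Nekrashevych05}.

\subsection{Random walks}

Let $\Gamma$ be a finitely generated group with word length $|\cdot|$. A
probability measure $\mu$ on $\Gamma$ has a \emph{finite first moment} if
$\sum\mu(g)|g|<\infty$. It is \emph{Liouville} if every bounded function $f$ on
the subgroup $\langle\supp\mu\rangle$ satisfying $f(x)=\sum_g\mu(g)f(xg)$ is
constant; equivalently, the Poisson boundary of the random walk issued from $e$
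is trivial.

A measure with a finite first moment has finite entropy $H(\mu)$
(Lemma~\ref{lem:A2}). Its \emph{asymptotic entropy} is
$h(\mu)=\lim H(\mu^n)/n$, where $\mu^n$ is the $n$-th convolution power.

\begin{theorem}[\cite{Derriennic80,Kaimanovich-Vershik83}]\label{thm:entr}
A probability measure $\mu$ of finite entropy on a countable group is Liouville
if and only if $h(\mu)=0$.
\end{theorem}

\begin{defn}
A probability measure $\mu$ is \emph{centered} if $\sum\mu(g)\chi(g)=0$ for
every $\mu$-integrable homomorphism $\chi:\langle\supp\mu\rangle\to\R$.
\end{defn}

Symmetric measures are centered, and so are all measures on a periodic group.
If $\mu$ is centered, then so is the reflected measure
$\check\mu(g)=\mu(g^{-1})$.

\subsection{The group $\G$}\label{sec:def}

Identify $X=\{0,1,\dots,7\}$ with the vector space $(\Z/2)^3$ by means of binary
digits, and denote its addition by $\oplus$. Thus $1\oplus2=3$ and
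$1\oplus3=2$. For $a\in X$ let $\tau_a$ be the rooted automorphism
$x\mapsto x\oplus a$. Define two more automorphisms recursively, listing the
sections at $0,1,\dots,7$ in this order:
\begin{equation}\label{eq:bc}
b=\pair<b,\tau_2,e,\tau_1,e,e,e,e>\;,\qquad
c=\pair<c,e,e,e,e,\tau_4,e,e>\;.
\end{equation}
The six automorphisms $e,\tau_1,\tau_2,\tau_4,b,c$ are the states of a bounded
automaton. Put
$$
\G=\langle\tau_1,\tau_2,\tau_4,b,c\rangle\subset\bded(X)\;.
$$

\begin{theorem}\label{thm:main}
The group $\G$ is a $2$-group of exponential growth, and every probability
measure on $\G$ with a finite first moment is Liouville.
\end{theorem}

The last assertion is a special case of the following one.

\begin{theorem}\label{thm:bounded}
Let $X$ be any finite alphabet, and let $\Gamma$ be a finitely generated
subgroup of $\bded(X)$. Then every centered probability measure on $\Gamma$
with a finite first moment is Liouville.
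\end{theorem}

\subsection{Examples}

\begin{example}
The Basilica group and, more generally, the iterated monodromy groups of
postcritically finite polynomials are generated by bounded automata
\cite[Chapter~6]{Nekrashevych05}. Theorem~\ref{thm:bounded} applies to all of
them.
\end{example}

\begin{example}
Over the alphabet $\{0,1,2,3\}$ put
$$
t=\pair<e,t,e,e>(0\;1)\;,\qquad z=\pair<z,e,e,e>(2\;3)\;.
$$
Both automorphisms are automatic and bounded, and $t$ acts on binary words as
the adding machine. The conjugate $t^{-n}zt^n$ can change only the first
non-binary letter of a word. It does so precisely when the letters before it
form a prefix of $0^\infty\cdot t^n$. These infinite words are distinct for
distinct $n\in\Z$, whence $\langle t,z\rangle\cong\Z/2\wr\Z$.

If $\nu$ defines a transient walk on $\langle t\rangle$, then the measure
$\frac12(\delta_z+\nu)$ is not Liouville, because the configuration of lamps
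stabilizes \cite{Kaimanovich-Vershik83}. The choice $\nu=\delta_t$ shows that
centering cannot be omitted from Theorem~\ref{thm:bounded}. Now take $\nu(t^n)$
proportional to $(1+|n|)^{-1-\beta}$ with $0<\beta<1$. This shows that the
first moment cannot be replaced with a moment of any smaller order, even for
symmetric measures.
\end{example}

\section{Periodicity and growth of $\G$}\label{sec:group}

Throughout this Section $X=\{0,\dots,7\}$, as in Section~\ref{sec:def}.

\subsection{Sections of the generators}

Put $V=\{\tau_a:a\in X\}$. By \eqref{eq:bc}, the elements $b$ and $c$ are
distinct commuting involutions, so $D=\{e,b,c,bc\}$ is a group of order four.
Each $s\in D$ has the form
$$
s=\pair<s,\tau_{\Lambda_s(1)},\dots,\tau_{\Lambda_s(7)}>
$$
for a map $\Lambda_s:X\to X$, where we set $\Lambda_s(0)=0$. We have
$\Lambda_e=0$ and $\Lambda_{bc}=\Lambda_b\oplus\Lambda_c$, and the only non-zero
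values of $\Lambda_b$ and $\Lambda_c$ are
$$
\Lambda_b(3)=1\;,\qquad\Lambda_b(1)=2\;,\qquad\Lambda_c(5)=4\;.
$$
Consequently,
\begin{equation}\label{eq:nil}
\Lambda_s\circ\Lambda_s\circ\Lambda_s=0\qquad\text{for all }s\in D\;.
\end{equation}

For $s\in D$ and $x\in X$ put $s[x]=\tau_xs\tau_x$. This element fixes the first
level, and its section at $p\in X$ is
\begin{equation}\label{eq:sec}
s[x]_p=\begin{cases}s&\text{if }p=x\;,\\
\tau_{\Lambda_s(p\oplus x)}&\text{otherwise}\;.\end{cases}
\end{equation}
We shall also use the relation
\begin{equation}\label{eq:move}
\tau_a\,s[x]=s[x\oplus a]\,\tau_a\;.
\end{equation}

\subsection{Periodicity}

The following argument is of the type introduced by Grigorchuk
\cite{Grigorchuk80}. Periodicity criteria for related groups can be found in
\cite{Bartholdi-Sunic01,Petschick23}.

\begin{proposition}\label{pr:torsion}
The order of every element of $\G$ is a power of $2$.
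\end{proposition}

\begin{proof}
Call an element \emph{good} if its order is a power of $2$. An automorphism
which fixes the first level is good if all its first level sections are good.
We show by induction on $n$ that any product $g$ of $n$ elements of $D$ and of
any number of elements of $V$ is good. This is clear for $n=0$. For $n\ge1$ we
may assume, after a conjugation, that
\begin{equation}\label{eq:word}
g=s_1\tau_{a_1}s_2\tau_{a_2}\cdots s_n\tau_{a_n}\;,\qquad s_i\in D\;.
\end{equation}
Call the expression \eqref{eq:word} \emph{uniform} if $n$ is odd and
$a_1=\dots=a_n\ne0$.

\medskip

Suppose first that \eqref{eq:word} is not uniform. If some $a_i$ vanishes, then
either $n=1$ and $g\in D$, or two cyclically consecutive factors from $D$ merge
and the induction hypothesis applies. So let all $a_i$ be non-zero. Put $x_1=0$
and $x_{i+1}=x_i\oplus a_i$, and let $a=x_{n+1}$. By \eqref{eq:move},
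$$
g=s_1[x_1]\cdots s_n[x_n]\,\tau_a\;.
$$

If $a=0$, then $n\ge2$ and $g$ fixes the first level. By \eqref{eq:sec}, its
section at $p$ has one factor from $D$ for each $i\le n$ with $x_i=p$, and the
other factors lie in $V$. Since $x_1\ne x_2$, there are fewer than $n$ such
indices. Hence $g$ is good.

If $a\ne0$, then
$$
g^2=s_1[x_1]\cdots s_n[x_n]\;s_1[x_1\oplus a]\cdots s_n[x_n\oplus a]
$$
fixes the first level. Its section at $p$ has one factor from $D$ for each
$i\le n$ with $x_i\in\{p,p\oplus a\}$. Suppose that this holds for all $i\le n$.
Since $x_1=0$, the points $x_1,\dots,x_{n+1}$ then all lie in $\{0,a\}$. Thus all
$a_i$ are equal to $a$, and $n$ is odd because their sum is non-zero. This
contradicts non-uniformity. So every first level section of $g^2$ has fewer than
$n$ factors from $D$, and $g$ is good.

\medskip

Suppose now that \eqref{eq:word} is uniform, with $a_i=a$, and put
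$s_{i+n}=s_i$. Then
$$
g^2=s_1[0]\,s_2[a]\,s_3[0]\cdots s_{2n-1}[0]\,s_{2n}[a]\;.
$$
The sections of $g^2$ at the letters other than $0$ and $a$ lie in $V$. By
\eqref{eq:chain}, its sections at $0$ and $a$ are $g_0g_a$ and $g_ag_0$, so they
are conjugate. Hence $g$ is good provided that
$$
g'=(g^2)_0=s_1\tau_{\Lambda_{s_2}(a)}\,s_3\tau_{\Lambda_{s_4}(a)}\cdots
s_{2n-1}\tau_{\Lambda_{s_{2n}}(a)}
$$
is good. This is again an expression of the form \eqref{eq:word}, with the same
$n$ and the same first factor $s_1$. If it is not uniform, we are done by the
first part. If it is uniform, then the common index of its factors from $V$ is
$\Lambda_{s_{n+1}}(a)=\Lambda_{s_1}(a)$, because $n+1$ is even. By
\eqref{eq:nil}, at most three repetitions of the passage from $g$ to $g'$ lead to
a non-uniform expression.
\end{proof}

\subsection{Exponential growth}

Let $P=\{0,1,2,3\}$, which is a subspace of $X$. The maps $\Lambda_b$ and
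$\Lambda_{bc}$ agree on $P$ and send it into itself. Let $\lambda$ be the linear
involution of $P$ which exchanges $1$ and $2$.

For $y\in P$ and a family $\mathbf s=(s_p)_{p\in P}$ of elements of $\{b,bc\}$
define the \emph{round}
$$
R(y,\mathbf s)=s_y[y]\;s_{y\oplus1}[y\oplus1]\;s_{y\oplus2}[y\oplus2]\;
s_{y\oplus3}[y\oplus3]\;.
$$
(In this subsection a subscript of the letter $s$ is an index, not a section.)

\begin{lem}\label{lem:round}
The round $R(y,\mathbf s)$ fixes the first level, and its section at $p\in P$ is
$s_p[\lambda(p\oplus y)]\,\tau_3$.
\end{lem}

\begin{proof}
Number the four factors by $i=0,1,2,3$, and write $p=y\oplus j$. By
\eqref{eq:sec}, the factor number $j$ contributes $s_p$ to the section, and a
factor number $i\ne j$ contributes $\tau_{\Lambda_b(i\oplus j)}$. For
$j=0,1,2,3$ the sum of $\Lambda_b(i\oplus j)$ over $i<j$ is, respectively,
$$
0\;,\quad\Lambda_b(1)=2\;,\quad\Lambda_b(2)\oplus\Lambda_b(3)=1\;,\quad
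\Lambda_b(3)\oplus\Lambda_b(2)\oplus\Lambda_b(1)=3\;.
$$
In each case it equals $\lambda(j)$. The sum over all $i\ne j$ is
$\Lambda_b(1)\oplus\Lambda_b(2)\oplus\Lambda_b(3)=3$. So the section is
$\tau_{\lambda(j)}\,s_p\,\tau_{\lambda(j)\oplus3}=s_p[\lambda(j)]\,\tau_3$.
\end{proof}

Call a sequence $x_1,\dots,x_n\in P$ \emph{separating} if the $2^n$ products
\begin{equation}\label{eq:sep}
s_1[x_1]\,s_2[x_2]\cdots s_n[x_n]\;,\qquad s_i\in\{b,bc\}\;,
\end{equation}
are pairwise distinct elements of $\G$.

\begin{lem}\label{lem:sep}
For every $k\ge0$ there is a separating sequence of length $4^k$.
\end{lem}

\begin{proof}
Any sequence of length one is separating. Let $x_1,\dots,x_n$ be separating. Put
$\epsilon_i=0$ for odd $i$ and $\epsilon_i=3$ for even $i$, and let
$y_i=\lambda(x_i\oplus\epsilon_i)$. We claim that the sequence of length $4n$
obtained by concatenating the blocks
$$
y_i\;,\ y_i\oplus1\;,\ y_i\oplus2\;,\ y_i\oplus3\qquad(i=1,\dots,n)
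$$
is separating.

The products \eqref{eq:sep} associated with it are the elements
$$
g=R(y_1,\mathbf s_1)\cdots R(y_n,\mathbf s_n)\;,\qquad
\mathbf s_i=(s_{i,p})_{p\in P}\;.
$$
Fix $p\in P$. We compute the section of $g$ at $p$ by Lemma~\ref{lem:round} and
move all the factors $\tau_3$ to the right by \eqref{eq:move}. Since
$\lambda(p\oplus y_i)=\lambda(p)\oplus x_i\oplus\epsilon_i$, we get
\begin{align*}
g_p&=\prod_{i=1}^n\Bigl(s_{i,p}[\lambda(p)\oplus x_i\oplus\epsilon_i]\,
\tau_3\Bigr)
=\Bigl(\prod_{i=1}^ns_{i,p}[\lambda(p)\oplus x_i]\Bigr)\tau_3^n\\
&=\tau_{\lambda(p)}\Bigl(\prod_{i=1}^ns_{i,p}[x_i]\Bigr)\tau_{\lambda(p)}\,
\tau_3^n\;.
\end{align*}
As $x_1,\dots,x_n$ is separating, $g_p$ determines $s_{1,p},\dots,s_{n,p}$.
Therefore $g$ determines all $4n$ elements $s_{i,p}$.
\end{proof}

\begin{proposition}\label{pr:growth}
The group $\G$ has exponential growth. Its growth rate with respect to the
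generating set $V\cup D$ is at least $\sqrt2$.
\end{proposition}

\begin{proof}
A product \eqref{eq:sep} is equal to
$\tau_{x_1}s_1\tau_{x_1\oplus x_2}s_2\cdots s_n\tau_{x_n}$, so its length is at
most $2n+1$. By Lemma~\ref{lem:sep}, the ball of radius $2\cdot4^k+1$ has at
least $2^{4^k}$ elements for every $k$. The growth rate exists as a limit by
submultiplicativity, and the claim follows.
\end{proof}

\section{Reduction to the Mother group}\label{sec:mother}

\subsection{The Mother group}

From now on $X$ is an arbitrary alphabet with $d\ge2$ letters. Fix $o\in X$ and
put $\overline X=X\setminus\{o\}$.

\begin{defn}[\cite{BKN10}]
Let $A=\sym X$ be the group of rooted automorphisms. Let $B$ be the finite group
of all automorphisms $g$ which fix the letter $o$ and satisfy $g_o=g$ and
$g_x\in A$ for $x\in\overline X$. The \emph{Mother group} is
$\mthr=\mthr(X)=\langle A,B\rangle$.
\end{defn}

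Let $\hm=\hm(X)=\mthr\wr\sym X$ be the group of all automorphisms whose first
level sections lie in $\mthr$. It contains $\mthr$.

\begin{theorem}[{\cite[Section~3]{BKN10}}]\label{thm:reduc}
For every finitely generated subgroup $\Gamma$ of $\bded(X)$ there is an integer
$N$ such that $\Gamma$ is isomorphic to a subgroup of $\hm(X^N)$.
\end{theorem}

The group $\G$ is contained in $\mthr(\{0,\dots,7\})$ by its very definition, so
this theorem is not needed for the Main Result.

\subsection{Deduction of the main theorems}

In Section~\ref{sec:liouville} we shall prove

\begin{theorem}\label{thm:mother}
If $\mu$ is a centered probability measure on $\hm(X)$ with a finite first
moment, then $h(\mu)=0$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:bounded} and~\ref{thm:main}]
Embed $\Gamma$ into $\hm(X^N)$ by Theorem~\ref{thm:reduc}. A homomorphism of
finitely generated groups is Lipschitz, so the image of a measure $\mu$ with a
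finite first moment again has a finite first moment. Being centered and being
Liouville depend only on the pair $(\langle\supp\mu\rangle,\mu)$. Thus
Theorem~\ref{thm:bounded} follows from Theorems~\ref{thm:mother}
and~\ref{thm:entr}.

The group $\G$ is a $2$-group by Proposition~\ref{pr:torsion}, so all measures on
it are centered. It has exponential growth by Proposition~\ref{pr:growth}. This
gives Theorem~\ref{thm:main}.
\end{proof}

\subsection{The action on the boundary}

The group $\hm$ is generated by the finite symmetric set $S$ consisting of
\begin{itemize}
\item the automorphisms all of whose first level sections lie in $A$, and
\item the automorphisms which fix the first level, whose section at $o$ lies in
$B$, and whose other first level sections are trivial.
\end{itemize}
We denote by $|\cdot|$ the word length on $\hm$ with respect to $S$, and by
$\ell(\cdot)$ the word length on $\mthr$ with respect to $A\cup B$. It is
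immediate from the definitions that for $s\in S$, $k\ge2$ and $v\in X^k$
\begin{equation}\label{eq:types}
s_v\in B\ \text{ if }v=o^k\;,\qquad
s_v\in A\ \text{ if }v\in o^{k-1}\overline X\;,\qquad
s_v=e\ \text{ otherwise}\;.
\end{equation}

Put $\xi=o^\infty\in X^\omega$, and consider the increasing sequence of finite
sets and its union
$$
U_k=\{v\xi:v\in X^k\}\;,\qquad\Omega=\bigcup_kU_k\;.
$$

\begin{lem}\label{lem:cut}
The set $\Omega$ is $\hm$-invariant, and $|U_k\mathbin{\triangle}U_ks|\le2d$ for
all $s\in S$ and $k\ge2$.
\end{lem}

\begin{proof}
We have $(v\xi)\cdot s=(v\cdot s)(\xi\cdot s_v)$. Elements of $B$ fix $\xi$, and
elements of $A$ change only its first letter. By \eqref{eq:types}, $s$ maps $U_k$
into $U_{k+1}$ and takes at most $d-1$ of its points out of $U_k$. It remains to
note that $U_k$ and $U_ks$ have the same cardinality.
\end{proof}

\section{The Liouville property of the Mother group}\label{sec:liouville}

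\subsection{Recurrence}

For symmetric finitely supported measures the next statement is an instance of
the Nash-Williams criterion, which was applied to bounded automata by Bondarenko
\cite{Bondarenko07}. For $\Z$ acting on itself it is the theorem of Chung and
Fuchs \cite{Chung-Fuchs51}.

\begin{proposition}\label{pr:rec}
Let a group $\Gamma$ with a finite symmetric generating set $S$ act on the right
on a set $\Omega$. Suppose that $\Omega$ is the union of an increasing sequence
of finite sets $U_k$ such that $|U_k\mathbin{\triangle}U_ks|\le C$ for all $k$ and
all $s\in S$. Let $\mu$ be a centered probability measure on $\Gamma$ with a
finite first moment. Then every state of the Markov chain on $\Omega$ which moves
from $x$ to $xg$ with probability $\mu(g)$ is recurrent.
\end{proposition}

\begin{proof}
Let $Qf(x)=\sum_g\mu(g)f(xg)$ be the Markov operator. It is an average of unitary
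operators on $\ell^2(\Omega)$, and for real $f\in\ell^2(\Omega)$
\begin{equation}\label{eq:dir}
\langle f-Qf,f\rangle=\frac12\sum_g\mu(g)\sum_x\bigl(f(x)-f(xg)\bigr)^2\;.
\end{equation}
Suppose that a state $y$ is transient, and let $u=\sum_{n\ge0}Q^n\delta_y$ be the
Green function. Then
$$
0\le u\le u(y)<\infty\;,\qquad u-Qu=\delta_y\;.
$$
Put $K=\langle\supp\mu\rangle$ and $\nabla_g(x)=u(x)-u(xg)$.

\medskip

We first show that $\nabla_g\in\ell^2(\Omega)$ for all $g\in K$. For
$0<\theta<1$ the function $u_\theta=\sum_n\theta^nQ^n\delta_y$ is non-negative,
lies in $\ell^2(\Omega)$, and satisfies
$u_\theta-Qu_\theta=\delta_y-(1-\theta)Qu_\theta$. Hence
$$
\langle u_\theta-Qu_\theta,u_\theta\rangle\le u_\theta(y)\le u(y)\;.
$$
As $\theta\to1$, the functions $u_\theta$ converge to $u$ pointwise. By
\eqref{eq:dir} and Fatou's lemma,
$$
\sum_g\mu(g)\,\|\nabla_g\|_2^2\le2u(y)\;.
$$
So $\nabla_g\in\ell^2(\Omega)$ for $g\in\supp\mu$. This extends to $K$ by the
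identities
\begin{equation}\label{eq:cocycle}
\nabla_{gh}(x)=\nabla_g(x)+\nabla_h(xg)\;,\qquad
\nabla_{g^{-1}}(x)=-\nabla_g(xg^{-1})\;.
\end{equation}

\medskip

Next define, for $g\in K$,
$$
\chi_k(g)=\sum_{x\in U_k}\nabla_g(x)=\sum_{x\in U_k}u(x)-\sum_{x\in U_kg}u(x)\;.
$$
The triangle inequality gives $|U_k\mathbin{\triangle}U_kg|\le C|g|$, so that
\begin{equation}\label{eq:lip}
|\chi_k(g)|\le C\,u(y)\,|g|\;.
\end{equation}
Summing the equation $u-Qu=\delta_y$ over $U_k$, we obtain
\begin{equation}\label{eq:one}
\sum_g\mu(g)\chi_k(g)=1\qquad\text{whenever }y\in U_k\;.
\end{equation}
Finally, by \eqref{eq:cocycle}, for $g,h\in K$
$$
\bigl|\chi_k(gh)-\chi_k(g)-\chi_k(h)\bigr|
=\Bigl|\sum_{x\in U_kg}\nabla_h(x)-\sum_{x\in U_k}\nabla_h(x)\Bigr|
\le\sum_{x\in U_k\triangle U_kg}|\nabla_h(x)|\;.
$$
The last sum has at most $C|g|$ terms. Any given point of $\Omega$ belongs to
both $U_k$ and $U_kg$ for large $k$, and $\nabla_h$ vanishes at infinity because
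it is square summable. Therefore this sum tends to $0$ as $k\to\infty$.

By \eqref{eq:lip} and a diagonal argument, a subsequence of $(\chi_k)$ converges
pointwise on $K$. Its limit $\chi:K\to\R$ is a homomorphism by the previous
paragraph. By \eqref{eq:lip}, \eqref{eq:one} and dominated convergence, $\chi$ is
$\mu$-integrable and $\sum\mu(g)\chi(g)=1$. This is impossible, since $\mu$ is
centered.
\end{proof}

\subsection{The length of the rows}

Fix $k\ge2$. An element $g\in\hm$ may be regarded as a generalized permutation
matrix of order $d^k$: the row $v\in X^k$ has the single entry $g_v\in\mthr$, in
the column $v\cdot g$. We bound the total length of these entries in terms of the
action on $\Omega$.

Let $s_1\cdots s_m$ be a word over $S$, and let $0\le j<m$. The \emph{past} of
the time $j$ is the sequence
$$
\xi\;,\quad\xi\cdot s_j^{-1}\;,\quad\xi\cdot s_j^{-1}s_{j-1}^{-1}\;,\quad\dots\;,
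\quad\xi\cdot s_j^{-1}\cdots s_1^{-1}\;.
$$
We say that $j$ is \emph{$k$-remote} if this sequence leaves $U_{k-1}$, and does
so before any return to $\xi$.

\begin{lem}\label{lem:rows}
If $g\in\hm$ is represented by a word with exactly $r$ $k$-remote times, then
$$
\sum_{v\in X^k}\ell(g_v)\le2r+2d^k\;.
$$
\end{lem}

\begin{proof}
Let $s_1\cdots s_m$ be this word. Fix $v\in X^k$ and put
$v_j=v\cdot s_1\cdots s_j$. By \eqref{eq:chain},
$$
g_v=(s_1)_{v_0}(s_2)_{v_1}\cdots(s_m)_{v_{m-1}}\;.
$$
Mark a time $0\le j<m$ with the symbol $B$ if $v_j=o^k$, and with the symbol $A$
if $v_j\in o^{k-1}\overline X$. By \eqref{eq:types}, the factor $(s_{j+1})_{v_j}$
lies in the group with which $j$ is marked, and it is trivial if $j$ is unmarked.

Split the sequence of marked times into maximal runs carrying the same mark. Each
run contributes a single element of $A$ or of $B$ to $g_v$. If $r(v)$ denotes the
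number of $B$-runs which follow an $A$-run, then there are at most $2r(v)+2$ runs
in all. Hence $\ell(g_v)\le2r(v)+2$.

Let $j$ be the first time of a $B$-run which follows an $A$-run, and let $i<j$ be
the preceding marked time. Since $v_j=o^k$, the point
$\xi\cdot s_j^{-1}\cdots s_{l+1}^{-1}$ begins with $v_l$ for every $l<j$. For
$i<l<j$ we have $v_l\ne o^k$, so this point is not $\xi$. For $l=i$ its $k$-th
letter is not $o$, so it lies outside $U_{k-1}$. Thus $j$ is $k$-remote.

For a given $j$ there is exactly one $v$ with $v_j=o^k$. Therefore
$\sum_vr(v)\le r$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:mother}}

For every $g\in\hm$ fix a word $w(g)$ of length $|g|$ over $S$ which represents
it. Let $(\gamma_t)_{t\in\Z}$ be independent random elements with distribution
$\mu$. The product $Z_n=\gamma_1\cdots\gamma_n$ has distribution $\mu^n$ and is
represented by the word $w(\gamma_1)\cdots w(\gamma_n)$. Let $r_{k,n}$ be the
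number of $k$-remote times of this word.

\begin{lem}\label{lem:rare}
There are numbers $\varepsilon_k\to0$ such that $\E\,r_{k,n}\le\varepsilon_kn$ for
all $k\ge2$ and $n\ge1$.
\end{lem}

\begin{proof}
Let $g\in\supp\mu$ and $0\le l<|g|$, and let $f$ be the prefix of $w(g)$ of length
$l$. Consider the random path in $\Omega$ which starts from $\xi$ and applies,
letter by letter, first the word $f^{-1}$ and then the words
$$
w(\gamma_0)^{-1},\ w(\gamma_{-1})^{-1},\ w(\gamma_{-2})^{-1},\ \dots
$$
Denote by $p_k(g,l)$ the probability that this path leaves $U_{k-1}$ before any
return to $\xi$, and put
$$
\varepsilon_k=\sum_g\mu(g)\sum_{l=0}^{|g|-1}p_k(g,l)\;.
$$
Every time of the word $w(\gamma_1)\cdots w(\gamma_n)$ is specified by an index
$1\le t\le n$ and a prefix of $w(\gamma_t)$ of some length $l<|\gamma_t|$.
Conditionally on $\gamma_t=g$, the past of this time is distributed as an initial
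segment of the above path. So this time is $k$-remote with conditional probability
at most $p_k(g,l)$, and $\E\,r_{k,n}\le\varepsilon_kn$.

\medskip

We claim that the path almost surely returns to $\xi$. Put $y=\xi\cdot f^{-1}$ and
$y'=y\cdot g$. The positions of the path at the ends of the successive words
$f^{-1},w(\gamma_0)^{-1},\dots$ form the Markov chain on $\Omega$ defined by
$\check\mu$ and issued from $y$. The measure $\check\mu$ is centered and has a
finite first moment. By Lemma~\ref{lem:cut} and Proposition~\ref{pr:rec}, all
states of this chain are recurrent.

The chain goes from $y'$ to $y$ with probability at least $\mu(g)>0$, so $y$ and
$y'$ belong to the same recurrent class. Hence the chain almost surely visits $y'$
infinitely often. By the strong Markov property, almost surely one of these visits
is followed by the word $w(g)^{-1}$. After the first $|g|-l\ge1$ letters of that
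word the path is at $y\cdot f=\xi$. This proves the claim.

Up to its first return the path visits only finitely many points, and they all lie
in $U_{k-1}$ for large $k$. Therefore $p_k(g,l)\to0$ as $k\to\infty$. Since
$\sum\mu(g)|g|<\infty$, dominated convergence gives $\varepsilon_k\to0$.
\end{proof}

We can now apply the row inequality of \cite{BKN10} on the level $k$. The element
$Z_n$ is determined by the permutation which it induces on $X^k$ and by the $d^k$
entries $(Z_n)_v$. By Lemma~\ref{lem:A1},
$$
H(\mu^n)\le\log\bigl((d^k)!\bigr)+\sum_{v\in X^k}H\bigl((Z_n)_v\bigr)\;.
$$
Put $\kappa=\log(2|A\cup B|)$. By Lemmas~\ref{lem:A2}, \ref{lem:rows}
and~\ref{lem:rare},
$$
\sum_{v\in X^k}H\bigl((Z_n)_v\bigr)
\le\kappa\sum_{v\in X^k}\Bigl(1+\E\,\ell\bigl((Z_n)_v\bigr)\Bigr)
\le\kappa\bigl(3d^k+2\varepsilon_kn\bigr)\;.
$$
Dividing by $n$ and letting $n\to\infty$ with $k$ fixed, we obtain
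$h(\mu)\le2\kappa\varepsilon_k$. The constant $\kappa$ does not depend on $k$, and
$\varepsilon_k\to0$. Hence $h(\mu)=0$. \qed

\subsection{The rate of escape}

Let $K$ be a countable group with a proper left-invariant metric, and let $\mu$ be
a Liouville measure with a finite first moment whose support generates $K$ as a
semigroup. Karlsson and Ledrappier \cite{Karlsson-Ledrappier07} proved that the
rate of escape of the random walk is then the mean of a Lipschitz homomorphism
$K\to\R$. Apply this to the subgroup $K=\langle\supp\mu\rangle$ of $\G$, with the
metric induced from $\G$. Since $K$ is periodic, it is generated by $\supp\mu$ as
a semigroup and has no non-zero homomorphisms to $\R$. Theorem~\ref{thm:main} thus
implies

\begin{cor}
The group $\G$ has exponential growth, but every random walk on $\G$ with a finite
first moment has zero rate of escape.
\end{cor}

\begin{rem}
By \cite{FHTV19}, every group of exponential growth carries a non-Liouville
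measure of finite entropy. By Theorem~\ref{thm:main}, finite entropy cannot be
strengthened to a finite first moment. Our argument says nothing about the
conditions in between. Does every group of exponential growth carry, for each
$\alpha<1$, a non-Liouville measure with a finite moment of order $\alpha$?
\end{rem}

\appendix
\section{Entropy inequalities}

The entropy $H(Z)$ of a random variable $Z$ with countably many values is the
entropy of its distribution. The first lemma is the usual subadditivity of
entropy; a proof is given in the Appendix of \cite{BKN10}.

\begin{lem}\label{lem:A1}
If $Z$ is a function of $Z_1,\dots,Z_m$, then $H(Z)\le H(Z_1)+\dots+H(Z_m)$.
Moreover, a random variable with at most $N$ values has entropy at most $\log N$.
\end{lem}

\begin{lem}\label{lem:A2}
Let $\ell$ be the word length on a group with respect to a symmetric generating
set of $N$ elements. Then any random element $Z$ of this group satisfies
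$$
H(Z)\le\bigl(1+\E\,\ell(Z)\bigr)\log(2N)\;.
$$
\end{lem}

\begin{proof}
There are at most $N^m$ elements of length $m$, so the function
$q(z)=\frac12(2N)^{-\ell(z)}$ has sum at most $1$. By Gibbs' inequality,
$$
H(Z)\le-\E\log q(Z)=\log2+\E\,\ell(Z)\log(2N)\;.\qedhere
$$
\end{proof}

\end{document}
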